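\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\dd}{\mathfrak d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
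\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Stable growth of Sobolev norms]{Stable polynomial growth of Sobolev norms for magnetic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger equation on the two-dimensional torus, in a magnetic field of nonzero flux. For every non-flat metric close to a flat one, we construct a small real potential, bounded with all its space and time derivatives, for which the $H^s$ norm of every nonzero smooth solution is $t^{s/4+o(1)}$ outside a set of times of density zero. Thus Bourgain's subpolynomial bound fails on an open set of operators. The proof uses a single KAM torus, near which the flux prevents the actions from commuting. It gives polynomial growth in every even dimension, and it shows that the gaps in the spectrum are $O(E^\eps)$.
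\end{abstract}

\maketitle

\section{Introduction and main result}

In this paper we exhibit an open set of Schr\"odinger operators on a closed manifold for which a smooth, bounded, real potential causes polynomial growth of Sobolev norms. The operators need not be integrable, and no description of their spectrum is required.
\medskip

Maspero and Robert~\cite{MR} proved polynomial upper bounds for a large class of linear time-dependent equations. Thomann~\cite{Th} showed that these bounds are attained, using a traveling wave in the lowest Landau level. His example is built on the exactly known spectrum of the harmonic oscillator, and the perturbation is not a multiplication operator. For the Laplacian on the square torus and a potential with bounded derivatives, Bourgain~\cite{Bo1} proved on the contrary that
\begin{equation}\label{bourgain}
\|u(t)\|_{H^s}\leq C_{s,\eps}(1+|t|)^\eps\|u_0\|_{H^s},\qquad \forall\, s,\eps>0 .
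\end{equation}
This bound holds on all flat tori, also with a periodic magnetic potential~\cite{BM,BLM}. It is natural to ask whether \eqref{bourgain} is the general rule on closed manifolds, up to exceptional resonant examples. We show that it is not.
\medskip

Let $g$ be a smooth metric on $\T^d=\R^d/2\pi\Z^d$, and let $L\to\T^d$ be a Hermitian line bundle with a smooth unitary connection $\nabla$. Locally $\nabla=d-i\mathcal A$, and the magnetic field is the closed $2$-form $B=d\mathcal A$. When $d=2$, the flux $\int B$ belongs to $2\pi\Z$ and vanishes if and only if $L$ is trivial. The magnetic Laplacian
$$H=\nabla^*\nabla$$
is nonnegative and has compact resolvent. We denote by $\HH^s$ the Sobolev space of sections of $L$, with norm $\|(1+H)^{s/2}u\|_{L^2}$. For a real function $V$ and $0<\kappa\leq1$ we study
\begin{equation}\label{eq}
\left\{
\begin{aligned}
&i\partial_tu=Hu+\kappa V(t,x)u,\quad (t,x)\in\R_+\times\T^d,\\
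&u(0,\cdot)=u_0 .
\end{aligned}
\right.
\end{equation}
We always require that
\begin{equation}\label{bounded}
\sup_{t,x}|\partial_t^j\partial_x^\alpha V(t,x)|\leq C_{j,\alpha},\qquad\forall\, j,\alpha .
\end{equation}
A set $\mathcal Z\subset\R_+$ has density one if $|\mathcal Z\cap[0,T]|/T\to1$. Our main result is the following.

\begin{thm}\label{thm-main}
The set of flat metrics on $\T^2$ has a neighborhood $\mathcal V$, open in the $C^\infty$ topology, with the following property. Let $g\in\mathcal V$ be non-flat, let $\nabla$ be any connection with $\int B\neq0$, and let $0<\kappa\leq1$. Then there exist a real potential $V$ satisfying \eqref{bounded}, with constants independent of $\kappa$, and a set $\mathcal Z\subset \R_+$ of density one such that:
\begin{enumerate}[$(i)$]
\item For every $u_0\in L^2$ and every $\gamma<1/2$,
$$\|\one_{H\leq t^\gamma}u(t)\|_{L^2}\longrightarrow0\quad\text{as } t\to+\infty,\ t\in\mathcal Z .$$
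\item For every smooth $u_0$ and all $s,\eps>0$, there is $C>0$ such that
$$\|u(t)\|_{\HH^s}\leq C(1+t)^{s/4+\eps},\qquad\forall\, t\geq0 .$$
\end{enumerate}
In particular, every nonzero smooth solution satisfies, for all $s>0$,
$$\lim_{t\to+\infty,\ t\in\mathcal Z}\frac{\log\|u(t)\|_{\HH^s}}{\log t}=\frac s4 .$$
\end{thm}

The hypotheses are open in the metric and involve the magnetic field only through its flux. The geodesic flow may have elliptic islands and chaotic zones. Item $(i)$ says that the whole mass of every solution goes to infinite frequency, including solutions which start inside an island. The potential is a typical realization of an explicit random sequence of pulses.
\medskip

We also obtain a purely spectral consequence: for the same operators, consecutive eigenvalues satisfy $E_{j+1}-E_j=O(E_j^\eps)$ for every $\eps>0$ (Theorem~\ref{thm-gap}). For the square torus without magnetic field, the corresponding question is that of the gaps between sums of two squares, where the classical bound is $O(E^{1/4})$, see~\cite{BC}.
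\medskip

The result has the following limits. The law of $V$ depends on $H$. The exponent $s/4$ is exact for our potentials, but we do not claim that it is maximal under \eqref{bounded}. Flat metrics, zero flux and odd dimensions are not covered.
\medskip

Let us describe the mechanism. Near a KAM torus of the geodesic flow there are approximate actions $I_1,I_2$. Without flux their quantizations commute, and one obtains the familiar lattice of quasimodes~\cite{CdV,Po}. With flux, their commutator is, to leading order, a nonzero constant. The plane of the actions then behaves like the lowest Landau level in~\cite{Th}, where a potential moves the states along its level lines. Here the effective potential is the average of $V$ over the invariant tori. It is homogeneous of degree $0$ in $I$, so its level lines are rays which go to infinity.

A wave does not stay near the KAM torus, and we know nothing about its motion elsewhere. We therefore do not follow it. We use the ray as a conducting wire in an electrical network: its presence bounds the effective resistance to high energies, whatever the rest of the network is.
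\medskip

We close this introduction with a review of related work. Subpolynomial bounds were obtained in~\cite{Wa,De1,BGMR,WX}, and by Bambusi and Langella~\cite{BL} for steep integrable quantum systems, whose actions commute by definition. On flat tori, smooth potentials with logarithmic growth were constructed in~\cite{Bo2,Ch}. For growth in perturbations of the harmonic oscillator, see~\cite{De2,Ma,FR,Th}. For random potentials which do not satisfy \eqref{bounded}, polynomial growth goes back to~\cite{Bo1}; see also~\cite{HSS}, and~\cite{Ne} for almost sure unboundedness. In particular, Erd\H{o}gan, Killip and Schlag~\cite{EKS} found the exponent $s/4$, in the mean, for Markovian forcing on the circle. There the irregularity in time is what bridges the spectral gaps.

The closest work on the magnetic side is that of Morin and Rivi\`ere~\cite{MoRi}; see also~\cite{Le}. On the flat torus, they observed that the flux rotates the momentum through a second order term in the commutator, and they deduced quantum unique ergodicity. Proposition~\ref{prop-slow}$(ii)$ is the analogue of this term near a KAM torus. The averaged evolution on Hilbert--Schmidt operators was used in~\cite{Pi,EKS}. Bounding a resistance by a flow is a classical method for Markov chains~\cite{Ly}, and the contraction property \eqref{markov} is standard for noncommutative Dirichlet forms~\cite{DL}.

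\section{Magnetic Laplacians with an invariant torus}

\subsection{Statement of the results}
We now work in dimension $d\geq 2$. Given global coordinates $x\in\R^d/2\pi\Z^d$ on the torus, we denote by $G(x)$ the inverse of the matrix of $g$, and by $\ov B$ the mean value of the antisymmetric matrix of $B$. We write $\ov B(a,a')=\sum\ov B_{jl}a_ja'_l$. A vector $\omega$ is Diophantine if, for some $D\geq1$, one has $|k\cdot\omega|\geq D^{-1}|k|^{-D}$ for all $k\in\Z^d\setminus\{0\}$.

\begin{assumption}\label{ass}
In some global coordinates, the following holds.
\begin{enumerate}[$(i)$]
\item There are constant vectors $c,\omega\in\R^d$, with $\omega$ Diophantine and $c\cdot\omega=1$, such that $G(x)c=\omega$ for all $x$.
\item If $a\in\R^d$ and $\dv(G(x)a)\equiv0$, then $a\in\R c$.
\item The matrix $\ov B$ is invertible.
\end{enumerate}
\end{assumption}

Here $\dv$ is the Euclidean divergence. Item $(i)$ says that $\{\xi=c\}$ is a KAM torus of the geodesic flow. Item $(iii)$ means that $d$ is even and $\int B^{d/2}\neq0$, so it does not depend on the coordinates. We set
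$$\gamma_d=\frac{2}{\max(4,d)} .$$

\begin{thm}\label{thm-gen}
Under Assumption~\ref{ass}, there is a random real potential $V$ which satisfies \eqref{bounded} with deterministic constants, such that for each $0<\kappa\leq1$ the following holds almost surely.
\begin{enumerate}[$(i)$]
\item There is a set $\mathcal Z$ of density one such that, for all $u_0\in L^2$ and $\gamma<\gamma_d$,
$$\|\one_{H\leq t^\gamma}u(t)\|_{L^2}\longrightarrow0\quad\text{as } t\to+\infty,\ t\in\mathcal Z .$$
\item For all smooth $u_0$ and all $s,\eps>0$, one has $\|u(t)\|_{\HH^s}=O(t^{s/4+\eps})$ as $t\to+\infty$.
\end{enumerate}
\end{thm}

By $(i)$, every nonzero solution satisfies $\|u(t)\|_{\HH^s}\geq t^{s/\max(4,d)-o(1)}$ along $\mathcal Z$. The two bounds match when $d=2$ and $d=4$.

\begin{thm}\label{thm-gap}
Under Assumption~\ref{ass}, the eigenvalues $E_0\leq E_1\leq\dots$ of $H$ satisfy $E_{j+1}-E_j\leq C_\eps(1+E_j)^\eps$ for every $\eps>0$.
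\end{thm}

The next statement shows that the assumption is stable.

\begin{prop}\label{prop-open}
The metrics satisfying items $(i)$ and $(ii)$ of Assumption~\ref{ass} form an open set in the $C^\infty$ topology. This set is dense in a neighborhood of the flat metrics. When $d=2$, it contains all the non-flat metrics of such a neighborhood.
\end{prop}

\subsection{Plan of the paper}
Section~\ref{sec3} contains the analysis near the KAM torus. In Section~\ref{sec4} we define the potential and prove Theorems~\ref{thm-gen} and~\ref{thm-gap}. In Section~\ref{sec5} we prove Proposition~\ref{prop-open} and deduce Theorem~\ref{thm-main}. The symbolic calculus is recalled in Appendix~\ref{app}.

\subsection{Notations}
The operator, Hilbert--Schmidt and trace norms are denoted by $\|\cdot\|=\|\cdot\|_\infty$, $\|\cdot\|_2$ and $\|\cdot\|_1$. By Weyl's law, $\Tr\one_{H\leq E}\leq CE^{d/2}$ for $E\geq1$. We set
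$$\alpha_t(Y)=e^{itH}Ye^{-itH},\qquad \ad Y=i[H,Y].$$
The identity $\ad Y=\alpha_1(Y)-Y-\int_0^1(\alpha_t(\ad Y)-\ad Y)\,dt$ gives, for $(q,q')=(2,2)$ or $(1,\infty)$,
\begin{equation}\label{dual}
|\Tr(Z\ad Y)|\leq\big(\|Y\|_{q'}+\|\ad Y\|_{q'}\big)\sup_{|t|\leq1}\|\alpha_t(Z)-Z\|_q .
\end{equation}

Since $B-\ov B$ is exact, $L$ has a unitary connection $\nabla^0$ with constant field $\ov B$. The operators $v_j=-i\nabla^0_j$ satisfy $[v_j,v_l]=i\ov B_{jl}$. After conjugation by $(\det g)^{1/4}$, we work in $L^2(dx)$, and
\begin{equation}\label{H}
H=\sum_{j,l}v_jG_{jl}v_l+\frac12\sum_j(b_jv_j+v_jb_j)+b_0
\end{equation}
with smooth real functions $b_0$ and $b=(b_1,\dots,b_d)$. We set
$$p=G(x)\xi\cdot\xi,\qquad p_h=p+h\,b(x)\cdot\xi ,$$
$$\{f,a\}=\partial_\xi f\cdot\partial_xa-\partial_xf\cdot\partial_\xi a,\qquad
\{f,a\}_h=\{f,a\}-h\ov B(\partial_\xi f,\partial_\xi a).$$
The bracket $\{\cdot,\cdot\}_h$ has constant coefficients, so it satisfies the Jacobi identity. Finally, $\Op=\Op_h$ is the magnetic Weyl quantization of Appendix~\ref{app}, in which $\xi$ corresponds to $hv$.

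\section{Study of the operator near the invariant torus}\label{sec3}

\subsection{Action-angle coordinates}
We decompose $I\in\R^d$ as $I=rc+\eta$, with $r=\omega\cdot I$ and $\omega\cdot\eta=0$. Let $\Gamma=\{(x,rc):x\in\T^d,\ r>0\}$.

\begin{lem}\label{lem-birk}
In a conic neighborhood of $\Gamma$ there are symplectic coordinates $(\theta,I)\in\T^d\times\R^d$, homogeneous in $\xi$ of degrees $0$ and $1$ and equal to $(x,\xi)$ on $\Gamma$, with the following properties.
\begin{enumerate}[$(i)$]
\item There is a function $F(I)$, homogeneous of degree $2$, such that $p-F(I)$ vanishes to infinite order on $\Gamma$. Moreover $\nabla F(rc)=2r\omega$.
\item Denote by $\av{\cdot}$ the mean value in $\theta$. There are real trigonometric polynomials $W_1(x),\dots,W_{d-1}(x)$ such that the gradients of
$$F_0=F,\quad F_1=\av{W_1},\quad\dots,\quad F_{d-1}=\av{W_{d-1}}$$
form a basis of $\R^d$ at each point $I=rc$, $r>0$.
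\end{enumerate}
\end{lem}

\begin{proof}
We use a generating function $x\cdot I+\psi(x,I)$, so that $\xi=I+\partial_x\psi$ and $\theta=x+\partial_I\psi$. Since $Gc=\omega$,
$$p=r^2+G\eta\cdot\eta+2r\,\omega\cdot\partial_x\psi+2G\eta\cdot\partial_x\psi+G\partial_x\psi\cdot\partial_x\psi .$$
Take $\psi\sim\sum_{k\geq2}r^{1-k}\psi_k(x,\eta)$, with $\psi_k$ a homogeneous polynomial of degree $k$ in $\eta$. The term of degree $k$ in $p$ is $r^{2-k}(2\omega\cdot\partial_x\psi_k+R_k)$, where $R_k$ depends only on the $\psi_l$ with $l<k$. As $\omega$ is Diophantine, we can choose a smooth $\psi_k$ which makes this term independent of $x$. We sum the series by Borel's lemma on $\{r=1\}$ and extend by homogeneity. This gives $(i)$.

At the first step, $\psi_2=\frac12M(x)\eta\cdot\eta$, where $M$ is the symmetric matrix with mean zero which solves $\omega\cdot\partial_xM=\ov G-G$, and $\ov G$ is the mean of $G$. We have $Mc=0$, hence $\theta=x+r^{-1}M\eta+O(|\eta|^2)$. Since
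$$\av W(I)=(2\pi)^{-d}\int W(x)\det(\partial_x\theta(x,I))\,dx ,$$
we obtain
$$a\cdot\nabla\av W(c)=(2\pi)^{-d}\int W\dv(Ma)\,dx .$$
Now $\omega\cdot\partial_x\dv(Ma)=-\dv(Ga)$. By Assumption~\ref{ass}$(ii)$, the kernel of $a\mapsto\dv(Ma)$ is therefore $\R c$. So the vectors $\nabla\av W(c)$ span $c^\perp$ when $W$ runs over the real trigonometric polynomials. Since $c\cdot\nabla F(c)=2$, item $(ii)$ holds at $I=c$, and on the whole ray by homogeneity.
\end{proof}

For functions $f,f'$ of $I$ only, we define
$$\{f,f'\}_B=-\ov B(\nabla f,\nabla f').$$
The following lemma is the place where the flux enters.

\begin{lem}\label{lem-av}
Let $f,f'$ be functions of $I$, and let $a$ be any function of $(\theta,I)$. Then
$$\av{\{f,a\}}=0,\qquad -\av{\ov B(\partial_\xi f,\partial_\xi f')}=\{f,f'\}_B .$$
\end{lem}

\begin{proof}
Set $\partial=\nabla f\cdot\partial_\theta$ and $\partial'=\nabla f'\cdot\partial_\theta$. Then $\{f,a\}=\partial a$ has mean zero. The function $y=x-\theta$ is periodic in $\theta$, and $\partial_\xi f=\{f,x\}=\nabla f+\partial y$. Likewise $\partial_\xi f'=\nabla f'+\partial'y$. In $\ov B(\partial_\xi f,\partial_\xi f')$, the terms linear in $y$ have mean zero. Two integrations by parts give $\av{\ov B(\partial y,\partial'y)}=\av{\ov B(\partial'y,\partial y)}$, so this term vanishes by antisymmetry.
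\end{proof}

\subsection{Slow symbols}
Fix $0<\nu\leq1/4$. For small $h>0$, set
$$\delta=h^\nu,\qquad\Omega_h=\big\{I:\ 1\leq r\leq4,\ |\eta|\leq2\delta^{1/2}\big\}.$$
Let $\cS$ be the space of families $a(\theta,I;h)$, supported in $\T^d\times\Omega_h$, such that
$$|\partial_\theta^\alpha\partial_I^\beta a|\leq C_{\alpha,\beta}\,\delta^{-|\beta|},\qquad\forall\,\alpha,\beta .$$
A smooth vector field maps $\cS$ into $\delta^{-1}\cS$, so Lemma~\ref{lem-calc} applies to these symbols. All identities below are understood modulo negligible symbols, in the sense of Appendix~\ref{app}, and asymptotic series are summed by Borel's lemma.

We will let $\nu$ tend to $0$, so we must keep track of the powers of $\delta$. We write $a=\cO(h^k)$ if $a\in h^k\delta^{-C}\cS$, and $X\lesssim Y$ if $X\leq C_\nu\delta^{-C}Y$. In both cases \emph{the exponent $C$ depends only on $d$}.

By Lemma~\ref{lem-birk}, $p-F$ is $O(h^\infty)$ with all its derivatives on $\T^d\times\Omega_h$. Hence $\{p,\cdot\}$ coincides on $\cS$ with $\cD_0=\nabla F\cdot\partial_\theta$. On $\Omega_h$ we have $\nabla F=2r\omega+O(\delta^{1/2})$. For small $h$ it follows that
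$$|k\cdot\nabla F|\geq D^{-1}|k|^{-D}\quad\text{if}\quad0<|k|\leq k_h:=\delta^{-1/(4D+4)} .$$
For $a=\sum a_k(I)e^{ik\cdot\theta}$, define
$$\cG a=\sum_{0<|k|\leq k_h}\frac{a_k(I)}{ik\cdot\nabla F(I)}e^{ik\cdot\theta}.$$
Derivatives of the denominators cost only powers of $|k|$, and the $a_k$ decay rapidly in $k$. Therefore
\begin{equation}\label{cohom}
\cG:\cS\longrightarrow\cS,\qquad\av{\cG a}=0,\qquad\cD_0\cG a=a-\av a .
\end{equation}
In the same way, if $W$ is a fixed smooth function of $x$, then $w=\cG W$ is bounded with all its derivatives on $\T^d\times\Omega_h$, and $\{p,w\}=W-\av W+O(h^\infty)$ there.

\begin{prop}\label{prop-slow}
Let $j_0\in\cS$ be independent of $\theta$. There is $j\in\cS$ such that $J=\Op(j)$ has the following properties.
\begin{enumerate}[$(i)$]
\item For all $k\geq0$, $\ad^kJ\in\delta^{-k}\Op(\cS)$.
\item $\ad J=\Op\big(\{F,j_0\}_B+\cO(h)\big)$.
\item For every $W\in C^\infty(\T^d,\R)$ there is $\zeta=\cO(1)$ such that
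$$ih^{-2}[W,J]=\ad\Op(\zeta)+\Op\big(\{\av W,j_0\}_B+\cO(h)\big).$$
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem-calc}, for $a\in\cS$ we have $h\ad\Op(a)=\Op(\cD a)$, with
\begin{equation}\label{D}
\cD a=\{p_h,a\}_h+\cO(h^2).
\end{equation}
Set $\hbar=h/\delta$. Since $h\leq\delta^2$, the same lemma shows that $\cD=\cD_0+\hbar\cR$, where $\cR$ maps $\cS$ into itself.

We define linear maps $\cT_k$, $\cN_k$ on the elements of $\cS$ which do not depend on $\theta$, by $\cT_0=\mathrm{Id}$ and
$$\cN_k=\av{\cR\cT_k\,\cdot\,},\qquad\cT_{k+1}=\cG\Big(\sum_{l=0}^k\cT_l\cN_{k-l}-\cR\cT_k\Big).$$
For $l\geq1$ the values of $\cT_l$ have mean zero, so the argument of $\cG$ has mean zero. By \eqref{cohom}, the sums $\cT=\sum\hbar^k\cT_k$ and $\cN=\sum\hbar^k\cN_k$ satisfy $\cD\cT=\hbar\cT\cN$. We take $j=\cT j_0$. Then $\cD^kj=\hbar^k\cT\cN^kj_0$, which is $(i)$.

Next, $\hbar\cN_0j_0=\av{\cD j_0}$. By \eqref{D} and Lemma~\ref{lem-av},
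\begin{equation}\label{Dj}
\cD j=\av{\cD j_0}+\cO(h^2)=h\{F,j_0\}_B+\cO(h^2),
\end{equation}
which is $(ii)$.

To prove $(iii)$, let $w=\cG W$. On $\T^d\times\Omega_h$ we can write
$$W=\av W+hW'+\{p_h,w\}_h,\qquad W'=h^{-1}\big(\{p,w\}-\{p_h,w\}_h\big),$$
and $W'$ is bounded with all its derivatives. The Jacobi identity gives
$$\{W,j\}_h=\{\av W+hW',j\}_h+\{p_h,\{w,j\}_h\}_h-\{w,\{p_h,j\}_h\}_h .$$
Write $j=j_0+hj_1$, with $j_1=\cO(1)$. Using $\{\av W,j_0\}=0$, \eqref{D} and \eqref{Dj}, we get
$$\{W,j\}_h=\cD\{w,j\}_h+ha+\cO(h^2),$$
where
$$a=\{\av W,j_1\}+\{W',j_0\}-\{w,\{F,j_0\}_B\}-\ov B(\partial_\xi\av W,\partial_\xi j_0).$$
Each of the first three terms is a bracket with a function of $I$. Hence $\av a=\{\av W,j_0\}_B$ by Lemma~\ref{lem-av}. By \eqref{cohom}, $a=\av a+\cD\cG a+\cO(h)$. With $\zeta=\{w,j\}_h+h\cG a$, we obtain
$$\{W,j\}_h=\cD\zeta+h\{\av W,j_0\}_B+\cO(h^2).$$
Finally $ih^{-1}[W,J]=\Op(\{W,j\}_h+\cO(h^2))$ by Lemma~\ref{lem-calc}, and $(iii)$ follows.
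\end{proof}

\subsection{Comparison of two dyadic scales}
Let $\cW$ be the finite set made of $W_1,\dots,W_{d-1}$ and of the functions $\cos x_j$, $\sin x_j$. Fix $\phi\in C_c^\infty((-1,0))$ with $\phi\geq0$ and $\int\phi=1$. For $W\in\cW$, $0<\tau\leq1$ and $z\in\R$, let $S_{W,\tau}(z)$ be the unitary propagator from $t=-1$ to $t=0$ of
$$i\partial_tf=z\,\phi(t)\,\alpha_{\tau t}(W)f .$$
Its Dyson series is a power series in $z$, whose $k$-th coefficient has norm at most $\|W\|^k/k!$, and
\begin{equation}\label{X}
i\partial_zS_{W,\tau}(0)=X_{W,\tau}:=\int\phi(t)\,\alpha_{\tau t}(W)\,dt .
\end{equation}
For a Hilbert--Schmidt operator $A$ and $\mu>0$, we set
$$\dd_{\tau,\mu}(A)=\sup_{|t|\leq1}\|\alpha_t(A)-A\|_2+\sum_{W\in\cW}\frac1{2\mu}\int_{-\mu}^\mu\|[S_{W,\tau}(z),A]\|_2\,dz .$$

Fix a smooth function $\chi(r,\eta)$, supported in $\{1\leq r\leq2,\ |\eta|\leq1\}$, with $\int\chi\,dI=1$. Define
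$$\chi_{\lambda,\ell}(I)=\lambda^{-1}\ell^{1-d}\chi(r/\lambda,\eta/\ell),\qquad
\rho_{h,\nu}=h^d\Op_h(\chi_{1,h^\nu}).$$
One can think of $\rho_{h,\nu}$ as a mixed state of frequency $1/h$ located near the KAM torus.

\begin{prop}\label{prop-comp}
There are $C_0,\nu_0>0$, depending only on $d$, such that for each $0<\nu\leq\nu_0$ there is $h_\nu>0$ with the following properties. For $h\leq h_\nu$,
\begin{equation}\label{rho}
|\Tr\rho_{h,\nu}-1|\leq1/2,\qquad\|\rho_{h,\nu}\|_2\leq h^{d/2-C_0\nu}.
\end{equation}
Moreover, if $\nu'\in\{\nu,\nu/2\}$, $\tau=h^{2\nu}$ and $0<\mu\leq\tau$, then for every Hilbert--Schmidt operator $A$,
\begin{equation}\label{comp}
\big|\Tr\big(A(\rho_{h,\nu}-\rho_{h/2,\nu'})\big)\big|\leq\mu^{-1}h^{d/2-2-C_0\nu}\,\dd_{\tau,\mu}(A)+h^{1/2}\|A\| .
\end{equation}
\end{prop}

\begin{proof}
The bounds \eqref{rho} follow from Lemma~\ref{lem-calc}. We prove \eqref{comp} in two steps, and we write $\dd=\dd_{\tau,\mu}(A)$.
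\medskip

$\bullet$ \emph{The difference is a sum of brackets.} Since $\Op_{h/2}(a)=\Op_h(a(x,\xi/2))$ and $I$ is homogeneous,
$$\rho_{h,\nu}-\rho_{h/2,\nu'}=h^d\Op_h(\chi_{1,\delta}-\chi_{2,\delta'}),\qquad\delta'=2(h/2)^{\nu'}\in[\delta,2\delta^{1/2}].$$
Join $(1,\delta)$ to $(2,\delta')$ by a segment $(\lambda(t),\ell(t))$. Then
$$\frac d{dt}\chi_{\lambda,\ell}=-\dv_I\Big(\Big(\frac{\dot\lambda}\lambda\,rc+\frac{\dot\ell}\ell\,\eta\Big)\chi_{\lambda,\ell}\Big).$$
Hence $\chi_{1,\delta}-\chi_{2,\delta'}=\delta^{-d}\dv_IZ$, where the components of $Z(I)$ belong to $\cS$.

The vector fields $\ov B\nabla F_m$, $0\leq m\leq d-1$, are divergence free. By Lemma~\ref{lem-birk} and Assumption~\ref{ass}$(iii)$, they form a frame in a fixed neighborhood of the segment $\{rc:1\leq r\leq4\}$. So $Z=\sum_mf_m\ov B\nabla F_m$, with $f_m(I)\in\cS$, and
\begin{equation}\label{sum}
\rho_{h,\nu}-\rho_{h/2,\nu'}=h^d\delta^{-d}\sum_{m=0}^{d-1}\Op\big(\{F_m,f_m\}_B\big).
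\end{equation}

$\bullet$ \emph{Estimate of each bracket.} We claim that
\begin{equation}\label{claim}
\big|\Tr\big(A\Op(\{F_m,f_m\}_B)\big)\big|\lesssim\mu^{-1}h^{-2-d/2}\,\dd+h^{1-d}\|A\| .
\end{equation}
Apply Proposition~\ref{prop-slow} to $j_0=f_m$. The remainders $\Op(\cO(h))$ have trace norm $\lesssim h^{1-d}$. By \eqref{dual},
$$|\Tr(A\ad J)|+|\Tr(A\ad\Op(\zeta))|\lesssim h^{-1-d/2}\,\dd .$$
This proves \eqref{claim} for $m=0$. For $m\geq1$ and $W=W_m$, we have $\Tr(A[W,J])=\Tr([A,W]J)$, so it remains to show that
\begin{equation}\label{claim2}
|\Tr([A,W]J)|\lesssim\mu^{-1}h^{-d/2}\,\dd+h^{3-d}\|A\| .
\end{equation}

Fix an integer $K\geq3/\nu$. Let $P$ be the Taylor polynomial of degree $K-1$ at $0$ of $s\mapsto(\int\phi(t)e^{-st}dt)^{-1}$, and set $J'=P(\tau\ad)J$. Since $\tau=\delta^2$, Proposition~\ref{prop-slow}$(i)$ gives $J'\in\Op(\cS)$. By Taylor's formula,
$$\Big\|J-\int\phi(t)\,\alpha_{-\tau t}(J')\,dt\Big\|_1\leq C_\nu\sum_{k=K}^{2K}\tau^k\|\ad^kJ\|_1\lesssim\delta^Kh^{-d}\leq h^{3-d}.$$
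Up to an acceptable error, $\Tr([A,W]J)$ is thus equal to
$$\int\phi(t)\Tr\big([\alpha_{\tau t}(A),\alpha_{\tau t}(W)]J'\big)dt=\Tr\big([A,X_{W,\tau}]J'\big)+O\big(\dd\,\|J'\|_2\big).$$
Choose a polynomial $\pi$ such that $\frac12\int_{-1}^1\pi(s)s^kds$ is equal to $1$ for $k=1$, and to $0$ for the other integers $0\leq k\leq K$. From the Dyson series,
$$\Big\|X_{W,\tau}-\frac i{2\mu^2}\int_{-\mu}^\mu\pi(z/\mu)S_{W,\tau}(z)\,dz\Big\|\leq C_\nu\mu^K\leq C_\nu h^3 .$$
Therefore
$$|\Tr([A,X_{W,\tau}]J')|\leq C_\nu\mu^{-1}\dd\,\|J'\|_2+C_\nu h^3\|A\|\,\|J'\|_1 .$$
Since $\|J'\|_q\lesssim h^{-d/q}$, this proves \eqref{claim2} and \eqref{claim}.

We insert \eqref{claim} in \eqref{sum}. For $h$ small the constant $C_\nu$ is at most $h^{-\nu}$, and we obtain \eqref{comp} with a last term $h^{1-C_0\nu}\|A\|$. It suffices to take $\nu_0\leq 1/4$ with $C_0\nu_0\leq1/2$.
\end{proof}

\section{Proof of Theorems~\ref{thm-gen} and~\ref{thm-gap}}\label{sec4}

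\subsection{Definition of the potential}
Fix $m_0\geq1$ with $2^{-m_0}\leq\nu_0$. Choose an increasing sequence of integers $(n_m)_{m\geq m_0}$ such that $2^{-n_m}\leq h_{2^{-m}}$ and $n_m\geq m2^m$, and write $n_*=n_{m_0}$. For $n_m\leq n<n_{m+1}$, set
$$m(n)=m,\quad\nu_n=2^{-m},\quad\rho_n=\rho_{2^{-n},\nu_n},\quad\tau_n=2^{-2n\nu_n},\quad\mu_n=\kappa\,\tau_n^{m}.$$
Then $m(n)\to\infty$ and $\tau_n\to0$. Moreover
\begin{equation}\label{mu}
\mu_n^{-1}=2^{o(n)},\qquad\sup_n\mu_n\tau_n^{-j}\leq C_j\kappa\quad\text{for all } j\geq0 .
\end{equation}
The first property holds because $m2^{-m}\to0$, and the second because $m(n)\geq j$ for all but finitely many $n$.

Let $(\ell_k)_{k\geq1}$ be independent and uniform on $[1,2]$, and set $t_k=\ell_1+\dots+\ell_k$, $t_0=0$. On each interval $[t_{k-1},t_k]$, independently of everything else, we proceed as follows. With probability $1/2$ we set $V=0$. Otherwise we choose $n\geq n_*$ with probability proportional to $n^{-2}$, then $W$ uniformly in $\cW$ and $z$ uniformly in $[-\mu_n,\mu_n]$, and we set
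$$\kappa V(t,x)=\frac z{\tau_n}\,\phi\Big(\frac{t-t_k}{\tau_n}\Big)W(x).$$
The law of $V$ does not depend on $\kappa$, and \eqref{bounded} follows from \eqref{mu}.

Let $\cU(t,t')$ be the propagator of \eqref{eq}. It is unitary on $L^2$. By Gr\"onwall's lemma it is bounded on each $\HH^s$, uniformly for $|t-t'|\leq2$. The operators $\cU(t_k,t_{k-1})$ are independent copies of
$$U=Se^{-i\ell H},$$
where $\ell$ is uniform on $[1,2]$, and $S$ is independent of $\ell$ and equal either to $\mathrm{Id}$ or to $S_{W,\tau_n}(z)$.

The operator $\alpha_s(S_{W,\tau}(z))$ is given by the Dyson series with $\phi$ replaced by $\phi(\cdot-s/\tau)$. We differentiate it in $s$ and use \eqref{mu}. Uniformly in $n$, $W$ and $|z|\leq\mu_n$, this gives
\begin{equation}\label{adS}
\|\ad^jS\|+\mu_n\|\ad^j\partial_zS\|\leq C_j,\qquad\forall\, j\geq0 .
\end{equation}

\subsection{A Nash inequality}
For a self-adjoint Hilbert--Schmidt operator $A$, define $\Phi A=\EE(U^*AU)$ and
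\begin{align*}
\E(A)&=\|A\|_2^2-\|\Phi A\|_2^2\\
&=\EE\|U^*AU-\Phi A\|_2^2=\tfrac12\EE\|U^*AU-U'^*AU'\|_2^2 ,
\end{align*}
where $U'$ is an independent copy of $U$.

If $f$ is real, $1$-Lipschitz and $f(0)=0$, then $\|f(A)-f(A')\|_2\leq\|A-A'\|_2$. This is seen by taking matrix elements between eigenbases of $A$ and of $A'$. Hence
\begin{equation}\label{markov}
\E(f(A))\leq\E(A),\qquad\|f(A)\|_2\leq\|A\|_2 .
\end{equation}

Since $S=\mathrm{Id}$ with probability at least $1/2$, we have $\EE\|\alpha_\ell(A)-\Phi A\|_2^2\leq2\E(A)$. Also $\|[S,A]\|_2=\|U^*AU-\alpha_\ell(A)\|_2$. Therefore
\begin{equation}\label{SA}
\EE\|[S,A]\|_2^2\leq6\E(A).
\end{equation}
Likewise $\EE\|\alpha_\ell(A)-\alpha_{\ell'}(A)\|_2^2\leq8\E(A)$. Moreover $\min(1,\lambda^2)\leq C\,\EE|e^{i\ell\lambda}-e^{i\ell'\lambda}|^2$ for all $\lambda\in\R$. In an eigenbasis $(\psi_j)$ of $H$, we deduce
\begin{equation}\label{deph}
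\sum_{j,l}\min\big(1,(E_j-E_l)^2\big)|A_{jl}|^2\leq C\E(A),\qquad
\sup_{|t|\leq1}\|\alpha_t(A)-A\|_2^2\leq C\E(A).
\end{equation}
In particular, \eqref{SA} and \eqref{deph} give
\begin{equation}\label{dE}
\dd_{\tau_n,\mu_n}(A)\leq Cn^2\E(A)^{1/2}.
\end{equation}

Let $\sigma=\max(2-d/2,0)$, so that $\sigma+d/2=1/\gamma_d$.

\begin{prop}\label{prop-nash}
Let $\Pi$ be the orthogonal projector on an eigenspace of $H$, and let $0<\eps<1$. There is $C>0$ such that, for all self-adjoint Hilbert--Schmidt operators $A$ and all integers $N\geq0$,
$$\|A\Pi\|\leq CQ_N(A),\qquad Q_N(A):=2^{N(\sigma+\eps)}\E(A)^{1/2}+2^{-N(d/2-\eps)}\|A\|_2 .$$
\end{prop}

\begin{proof}
Let $\|A\|\leq1$ and $n_*\leq n\leq N$. We sum \eqref{comp} over the scales $2^{-n},\dots,2^{1-N}$, and we bound $\Tr(A\rho_N)$ by \eqref{rho}. Using \eqref{mu}, \eqref{dE} and $\nu_n\to0$, we find
\begin{equation}\label{wire}
|\Tr(A\rho_n)|\leq4\cdot2^{-n/2}+C_\eps Q_N(A).
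\end{equation}

Suppose that the proposition fails. Then there are $A_k$ and $N_k$ with $\|A_k\Pi\|=1$ and $Q_{N_k}(A_k)\to0$. Thus $\E(A_k)\to0$, and $N_k\to\infty$ because $\|A_k\|_2\geq1$. By \eqref{deph}, $\|(1-\Pi)A_k\Pi\|\to0$. Diagonalizing $\Pi A_k\Pi$, we find unit vectors $u_k$ in the range of $\Pi$ and real numbers $a_k$ such that
$$|a_k|\to1,\qquad\|(A_k-a_k)u_k\|_{L^2}\to0 .$$
Set $\wt A_k=\min(|A_k|,1)$. By the spectral theorem, $\|\wt A_ku_k-u_k\|_{L^2}\to0$. By \eqref{markov}, $Q_{N_k}(\wt A_k)\to0$. Along a subsequence, $u_k$ converges to a unit vector $u_\infty$, and $\wt A_k$ converges weakly to a bounded operator $A_\infty$. We have $A_\infty u_\infty=u_\infty$.

By \eqref{dE}, $A_\infty$ commutes with $e^{itH}$, and with $S_{W,\tau_n}(z)$ for all $W\in\cW$, $n\geq n_*$ and $|z|\leq\mu_n$. By \eqref{X}, it commutes with $X_{W,\tau_n}$, which converges strongly to $W$ as $n\to\infty$. So $A_\infty$ commutes with the functions $\cos x_j$ and $\sin x_j$, and it is the multiplication by a bounded function $f$. Since it commutes with $H$, it preserves smooth sections, and $f$ is smooth. Then $[H,f]=0$ forces $df=0$. Hence $A_\infty=\mathrm{Id}$.

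Now fix $n$, apply \eqref{wire} to $\wt A_k$, and let $k\to\infty$. As $\rho_n$ is trace class, we get $|\Tr\rho_n|\leq4\cdot2^{-n/2}$. For $n$ large this contradicts \eqref{rho}.
\end{proof}

\subsection{Growth of Sobolev norms: proof of Theorem~\ref{thm-gen}$(i)$}
Fix $0<\gamma<\gamma_d$ and an integer $T\geq1$, and let $A=\one_{H\leq T^\gamma}$. By independence,
$$\EE\|A\,\cU(t_k,0)\psi_j\|_{L^2}^2=(\psi_j,\Phi^k(A)\psi_j)_{L^2}.$$
The definition of $\E$ and Weyl's law give
$$\sum_{k\geq0}\E(\Phi^kA)\leq\|A\|_2^2\leq CT^{\gamma d/2},\qquad\|\Phi^kA\|_2\leq\|A\|_2 .$$
Apply Proposition~\ref{prop-nash} to each $\Phi^kA$, with $2^N$ comparable to $T^{\gamma_d/2}$. By the Cauchy--Schwarz inequality,
\begin{align*}
\frac1T\sum_{k<T}\EE\|A\,\cU(t_k,0)\psi_j\|_{L^2}^2
&\leq C_{j,\eps}T^{\gamma d/4}\big(2^{N(\sigma+\eps)}T^{-1/2}+2^{-N(d/2-\eps)}\big)\\
&\leq C_{j,\eps}T^{\eps-(\gamma_d-\gamma)d/4}.
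\end{align*}
For $\eps$ small, this is summable over the powers $T$ of $2$. Consequently, almost surely, the Ces\`aro means of
$$k\longmapsto\|\one_{H\leq k^\gamma}\cU(t_k,0)\psi_j\|_{L^2}^2$$
tend to $0$. Take a positive sequence $\gamma^{(l)}$ increasing to $\gamma_d$. Almost surely, the bounded nonnegative sequence
$$e_k=\sum_{j,l\geq 0}2^{-j-l}\big\|\one_{H\leq k^{\gamma^{(l)}}}\cU(t_k,0)\psi_j\big\|_{L^2}^2$$
has Ces\`aro means tending to $0$. It therefore tends to $0$ along a set $\mathcal K$ of integers of density one. Since $\cU$ is unitary and the $\psi_j$ span a dense subspace,
\begin{equation}\label{escape}
\lim_{k\to\infty,\ k\in\mathcal K}\|\one_{H\leq k^\gamma}\cU(t_k,0)u_0\|_{L^2}=0,\qquad\forall\,u_0\in L^2,\ \forall\,\gamma<\gamma_d .
\end{equation}

The set $\mathcal Z=\bigcup_{k\in\mathcal K}[t_k,t_{k+1}]$ has density one, because $1\leq\ell_k\leq2$. Let $0<\gamma<\gamma'<\gamma_d$ and $t\in[t_k,t_{k+1}]$. The boundedness of $\cU(t_k,t)$ on $\HH^1$ gives, after taking adjoints,
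$$\|\one_{H\leq t^\gamma}\,\cU(t,t_k)\,\one_{H>k^{\gamma'}}\|\leq Ck^{(\gamma-\gamma')/2}.$$
Together with \eqref{escape} for $\gamma'$, this proves $(i)$.

\subsection{Bounds on Sobolev norms: proof of Theorem~\ref{thm-gen}$(ii)$}
Fix an integer $m>d$. In this paragraph the constants may depend on $m$. For $0<\beta\leq1$, set $R=(1+\beta H)^{-1}$. By \eqref{adS}, we have $\|[R,S]\|\leq C\beta$ and
$$R^{-m}SR^m=\sum_{j=0}^m\binom mj(-i\beta)^j(\ad^jS)R^j=\big(1+m\beta K+O(\beta^2)\big)S$$
in operator norm, where $K=(H-SHS^*)R$ is uniformly bounded. Define
$$\wt U=R^{-m}UR^m,\qquad\wt\Phi A=\EE(\wt U^*A\wt U).$$
We claim that, for $A$ self-adjoint,
\begin{equation}\label{davies}
\|\wt\Phi A\|_2^2\leq(1+C\beta^2)\|A\|_2^2 .
\end{equation}

Assume that $\|A\|_2=1$. In Hilbert--Schmidt norm,
$$\wt\Phi A=\Phi A+m\beta\,\EE\big(U^*(K^*A+AK)U\big)+O(\beta^2).$$
We expand the square. In the cross term we replace $\Phi A$ by $U^*AU$, at the cost of $O(\beta\E(A)^{1/2})$. This gives
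\begin{equation}\label{square}
\|\wt\Phi A\|_2^2\leq1-\E(A)+4m\beta\,\EE|\Tr(A^2K)|+C\beta\E(A)^{1/2}+C\beta^2 .
\end{equation}
If $S=\mathrm{Id}$, then $K=0$. Otherwise write $S=S(z)$ and $Y(z)=iS(z)^*\partial_zS(z)$. By \eqref{adS}, $\|Y\|+\|\ad Y\|\leq C/\mu_n$. Since $\partial_z(SHS^*)=S(\ad Y)S^*$, we have, with $Z=RA^2$,
$$\Tr(A^2K)=-\int_0^z\Tr\big(S(z')^*ZS(z')\ad Y(z')\big)\,dz' .$$
Moreover
$$\|S^*ZS-Z\|_1\leq C\beta+2\|[S,A]\|_2,\qquad\|\alpha_t(Z)-Z\|_1\leq2\|\alpha_t(A)-A\|_2 .$$
We replace $S^*ZS$ by $Z$ in the integral, and we use \eqref{dual} and \eqref{deph}:
$$|\Tr(A^2K)|\leq C\beta+C\E(A)^{1/2}+\frac C{\mu_n}\int_{-\mu_n}^{\mu_n}\|[S(z'),A]\|_2\,dz' .$$
By \eqref{SA}, $\EE|\Tr(A^2K)|\leq C\beta+C\E(A)^{1/2}$. Then \eqref{davies} follows from \eqref{square} and Young's inequality.

We iterate \eqref{davies} $k$ times, with $\beta=k^{-1/2}$ and $A=(1+H)^{-d}$, and get
$$\EE\big\|A^{1/2}R^{-m}\cU(t_k,0)R^mA^{1/2}\big\|_2^2=\Tr\big(A\,\wt\Phi^kA\big)\leq C .$$
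Since $\beta(1+H)\leq R^{-1}\leq1+H$, this implies
$$\EE\|\cU(t_k,0)\|^2_{\HH^{2m+d}\to\HH^{2m-d}}\leq Ck^m .$$
By the Borel--Cantelli lemma, this operator norm is almost surely $O(k^{m/2+1})$, for every $m$. Hence every smooth solution satisfies $\|u(t)\|_{\HH^{2m-d}}=O(t^{m/2+1})$. We interpolate with the conserved $L^2$ norm. For $s\leq2m-d$, the resulting exponent in $\HH^s$ is $s(m/2+1)/(2m-d)$, which tends to $s/4$ as $m\to\infty$. This proves $(ii)$.

\subsection{Gaps in the spectrum: proof of Theorem~\ref{thm-gap}}
Let $E=E_j\geq1$, assume that $\Lambda=E_{j+1}-E_j>0$, and take $A=\one_{H\leq E}$. Looking at matrix elements and using \eqref{adS}, we have for every $k$
$$\|(1-A)SA\|_2\leq\Lambda^{-k}\|(\ad^kS)A\|_2\leq C_k\Lambda^{-k}E^{d/4}.$$
The same bound holds for $AS(1-A)$. Since $A$ commutes with $H$,
$$\E(A)\leq\EE\|U^*AU-A\|_2^2=\EE\|[S,A]\|_2^2\leq C_k\Lambda^{-2k}E^{d/2}.$$
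Apply Proposition~\ref{prop-nash} to the lowest eigenspace, with $\eps=1/2$. For all $N\geq0$,
$$1\leq C_kE^{d/4}2^{2N}\Lambda^{-k}+CE^{d/4}2^{-N/2}.$$
Take the smallest $N$ for which the last term is at most $1/2$. We obtain $\Lambda^k\leq C_kE^{5d/4}$. As $k$ is arbitrary, the theorem follows.

\section{Verification of Assumption~\ref{ass} and proof of Theorem~\ref{thm-main}}\label{sec5}

We use Kolmogorov's theorem in the smooth category~\cite{Bost,Sa}, in the following form. Let $\omega_0$ be Diophantine, and consider a smooth Hamiltonian
$$\mathrm{const}+\omega_0\cdot(\xi-c_0)+\tfrac12G_0(x)(\xi-c_0)\cdot(\xi-c_0),\qquad\det\int G_0\,dx\neq0 .$$
Every Hamiltonian which is sufficiently $C^\infty$-close to it near $\{\xi=c_0\}$ has a smooth invariant Lagrangian torus. This torus is the image of an embedding which conjugates the linear flow $\omega_0$ to the Hamiltonian flow, and which tends in $C^2$ to $x\mapsto(x,c_0)$ as the perturbation tends to $0$.

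\begin{proof}[Proof of Proposition~\ref{prop-open}]
$\bullet$ \emph{Openness.} If $g_0$ satisfies $(i)$, then $p/2$ has the above form, and $\int G_0\,dx$ is positive definite. For $g$ close to $g_0$, the invariant torus is the graph of a closed $1$-form $\vartheta$. The projection of the embedding defines new global coordinates, $C^2$-close to the old ones, in which $G\vartheta=\omega_0$. The energy $\vartheta(\omega_0)$ is constant, so Cartan's formula gives $\mathcal L_{\omega_0}\vartheta=0$. Hence $\vartheta$ has constant coefficients. After multiplying $\vartheta$ and $\omega_0$ by the same constant, we get $(i)$ for $g$.

The matrix $G$ in the new coordinates is $C^1$-close to $G_0$. Item $(ii)$ says that the map $a\mapsto\dv(Ga)$, whose kernel contains $c$, has rank $d-1$. It therefore persists as well.
\medskip

$\bullet$ \emph{Density.} A flat metric is constant in suitable coordinates, so it satisfies $(i)$ for any Diophantine direction. Thus $(i)$ holds in a neighborhood of the flat metrics. Let $G$ satisfy $(i)$. Choose a constant symmetric matrix $Q$ with kernel $\R c$, and set
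$$G_s=G+sfQ,\qquad f(x)=\sum_j\cos x_j .$$
Then $G_sc=\omega$. The map $a\mapsto\dv(fQa)=Qa\cdot\nabla f$ is injective on $\R^d/\R c$. So is $a\mapsto\dv(G_sa)$, except for finitely many $s$. Hence $(ii)$ holds for all small $s\neq0$.
\medskip

$\bullet$ \emph{The case $d=2$.} Assume $(i)$. The symmetric matrix $G-\omega\otimes\omega$ vanishes on $c$, so
$$G=\omega\otimes\omega+f(x)\,e\otimes e$$
for a smooth function $f$ and a constant vector $e\neq0$ with $c\cdot e=0$. Then $\dv(Ga)=(a\cdot e)\,e\cdot\nabla f$. If $(ii)$ fails, then $e\cdot\nabla f=0$. In this case $e$ is a nowhere vanishing Killing field, which is $g$-orthogonal to the vector field $\omega$.

Let $g_0$ be flat, and fix two non-parallel Diophantine directions. For $g$ close to $g_0$ we obtain two systems of coordinates satisfying $(i)$, and the two corresponding vector fields $\omega,\omega'$ are independent at every point. If $(ii)$ fails in both systems, then $g$ has two Killing fields which are independent at every point. Its curvature is then constant, and it vanishes by the Gauss--Bonnet formula. So $g$ is flat.
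\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $\mathcal V$ be the neighborhood given by Proposition~\ref{prop-open} for $d=2$. In this dimension, Assumption~\ref{ass}$(iii)$ means that $\int B\neq0$, and $\gamma_2=1/2$. By Theorem~\ref{thm-gen}, almost every realization of $V$ satisfies $(i)$ and $(ii)$. The last assertion follows from $(i)$, $(ii)$ and the inequality $\|u(t)\|_{\HH^s}\geq t^{\gamma s/2}\|\one_{H>t^\gamma}u(t)\|_{L^2}$.
\end{proof}

\appendix

\section{The magnetic Weyl calculus}\label{app}

We recall the facts that we need about the magnetic Weyl quantization; see~\cite{MP,MoRi} for the general theory. For $y\in\R^d$, the unitary operator $e^{iy\cdot v}$ is the translation by $y$, combined with parallel transport for $\nabla^0$. For a Schwartz function on $\T^d\times\R^d$,
$$a(x,\xi)=\sum_{k\in\Z^d}\int\widehat a(k,y)e^{i(k\cdot x+y\cdot\xi)}dy ,$$
we set
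$$\Op_h(a)=\sum_{k\in\Z^d}\int\widehat a(k,y)\,e^{ihk\cdot y/2}\,e^{ik\cdot x}\,e^{ihy\cdot v}\,dy .$$
The commutation relations give the exact formulas
\begin{equation}\label{exact}
\begin{aligned}
e^{il\cdot x}\Op(a)&=\Op\big(e^{il\cdot x}a(x,\xi-hl/2)\big),\\
hv_j\Op(a)&=\Op\big(\xi_ja-\tfrac{ih}2\{\xi_j,a\}_h\big).
\end{aligned}
\end{equation}
For multiplication on the right, the two minus signs are replaced by plus signs. A family of symbols is called negligible if all its Schwartz seminorms are $O(h^\infty)$.

\begin{lem}\label{lem-calc}
Let $0<\nu\leq1/4$ and $\delta=h^\nu$. Let $a$ be supported in a fixed compact set, with $|\partial_{x,\xi}^\alpha a|\leq C_\alpha\delta^{-|\alpha|}$ for all $\alpha$.
\begin{enumerate}[$(i)$]
\item For $q=1,2$, one has $\|\Op(a)\|_q\leq Ch^{-d/q}\delta^{-4d-2}$. The quantization of a negligible symbol is $O(h^\infty)$ in trace norm, and so are its iterated commutators with $H$ and with smooth functions.
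\item $\Tr\Op(a)=(2\pi h)^{-d}\int a\,dx\,d\xi+O(h^\infty)$.
\item For $W\in C^\infty(\T^d,\R)$, modulo negligible symbols,
\begin{align*}
ih[H,\Op(a)]&=\Op\Big(\{p_h,a\}_h+\sum_{k\geq2}h^k\mathcal L_ka\Big),\\
ih^{-1}[W,\Op(a)]&=\Op\Big(\{W,a\}_h+\sum_{k\geq2}h^k\mathcal L'_ka\Big).
\end{align*}
The sums are asymptotic, and $\mathcal L_k,\mathcal L'_k$ are differential operators of order at most $k+1$, with smooth coefficients independent of $h$.
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ The norm $\|\Op(a)\|$ is at most $\sum_k\int|\widehat a|\,dy$, which is controlled by the $L^1$ norms of the derivatives of $a$ of order at most $2d+2$. By \eqref{exact}, $(1+h^2|v|^2)^d\Op(a)$ is the quantization of a symbol which involves at most $2d$ derivatives of $a$. By Weyl's law, $\|(1+h^2|v|^2)^{-d}\|_q\leq Ch^{-d/q}$. This gives the first bound. The same argument and \eqref{exact} give the statement on negligible symbols.

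$(ii)$ The kernel of $\Op(a)$ is smooth. On the diagonal, only the points with $hy\in2\pi\Z^d$ contribute. The point $y=0$ gives the main term. The others give $O(h^\infty)$, because $\widehat a$ decays rapidly in $\delta(|k|+|y|)$.

$(iii)$ We use \eqref{H}, expand the coefficients in Fourier series, and apply \eqref{exact} and Taylor's formula. Each additional order gains a factor $h/\delta$. By the Leibniz rule, the leading terms are $\{p_h,a\}_h$ and $\{W,a\}_h$. The corrections which carry a single extra factor $ih/2$ are imaginary when $a$ is real. They must cancel, since real symbols correspond to self-adjoint operators and the symbols produced by \eqref{exact} on the left and on the right are complex conjugate. The remaining terms have the stated form.
\end{proof}

\end{document}
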